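\documentclass[a4paper,10pt,leqno]{amsart}
\title{Centers of bicommutant categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\numberwithin{equation}{section}

\newcommand{\Bim}{\mathrm{Bim}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\op}{\mathit{op}}
\newcommand{\cB}{\mathcal B}
\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\IN}{\mathbb N}

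\begin{document}

\begin{abstract}
We prove that every unitary braided tensor category with countably many simple objects occurs as the Drinfeld center of a bicommutant category. This applies to all unitary modular tensor categories, whether or not they come from conformal nets. By the same method, we show that every such braided category is the categorical Connes invariant $\tilde\chi(M)$ of a McDuff factor.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The bimodules over a factor $R$ form a tensor category $\Bim(R)$ under Connes fusion, and its dualizable objects are the bimodules of finite index \cite{BDH}. One reason to study this category is the search for local three-dimensional topological field theories. A modular tensor category $\cB$ determines a Reshetikhin--Turaev theory, whose value on the circle is $\cB$. The value on a point should then be a tensor category whose Drinfeld center is $\cB$. In general no fusion category has this property; the Fibonacci category is already a counterexample.

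Henriques \cite{H1} proposed to look for the value on a point among the \emph{bicommutant categories}. Given a tensor category $\sT$ of bimodules over a hyperfinite factor $R$, its commutant $\sT'$ consists of the bimodules equipped with a unitary half-braiding with $\sT$. One calls $\sT$ a bicommutant category if the canonical functor $\sT\to\sT''$ is an equivalence. To our knowledge, the modular categories obtained so far as centers of bicommutant categories are the Drinfeld centers of unitary fusion categories \cite{HP1,HP2} and the representation categories of conformal nets of finite index \cite{H2}. To reach all unitary modular tensor categories along that route, one would have to show that each of them comes from a conformal net, and that is an open problem.

We give a direct construction, which uses neither modularity nor finiteness. Write $\Hilb(\cB)$ for the completion of $\cB$ under countable direct sums.

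\begin{theorem*}
Let $\cB$ be a unitary braided tensor category with countably many simple objects, and let $R$ be the hyperfinite $\mathit{II}_1$ factor. Then there is a bicommutant category $\sT\subset\Bim(R)$ and a unitary braided equivalence
\[
Z(\sT)\simeq\Hilb(\cB).
\]
In particular, the dualizable objects of $Z(\sT)$ form a copy of $\cB$.
\end{theorem*}

There is a second way in which bimodules give rise to braided categories. Connes' invariant $\chi(M)$ of a $\mathit{II}_1$ factor is the group of outer automorphism classes that are both approximately inner and centrally trivial \cite{Connes}, and Jones equipped it with a quadratic form $\kappa$ \cite{Jones}. Popa extended the definition to dualizable bimodules \cite{Popa1}, and Chen, Jones, and Penneys showed that the resulting category $\tilde\chi(M)$ has a unitary braiding \cite{CJP}. The Drinfeld centers of unitary fusion categories arise in this way \cite{CJP}, as do the representation categories of finite groups \cite{Chen}. We solve the realization problem for all countable categories:

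\begin{theorem*}
Let $\cB$ be a unitary braided tensor category with countably many simple objects. Then there is a McDuff $\mathit{II}_1$ factor $M$ with separable predual and a unitary braided equivalence
\[
\tilde\chi(M)\simeq\cB.
\]
\end{theorem*}

\noindent
It follows that every countable abelian group with a quadratic form is of the form $(\chi(M),\kappa)$.

Both proofs are based on pairs of commuting subfactors $P,Q\subset M$ of a type that we call \emph{cuts}. These are the inclusions $P\vee Q\subset M$ studied by Ocneanu, Popa, and Longo--Rehren \cite{Ocneanu,Popa1,LR}. The bimodules that are trivial over $Q$ and those that are trivial over $P$ form two categories that are each other's commutants. Their intersection is too large: it is a Drinfeld center, and for modular $\cB$ it contains a reversed copy of $\cB$ along with $\cB$ itself. The unwanted objects are attached to the position of the cut. Our main idea is to use the braiding to move the cut by an infinite amount, infinitely many times. This removes the unwanted objects and leaves exactly $\cB$. A diagonal argument, involving a second family of cuts, shows that the resulting category is still its own bicommutant.

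\subsection*{Outlook}

Conformal nets of finite index are fully dualizable objects of a $3$-category \cite{BDH5}, and so, assuming the cobordism hypothesis, they yield local field theories. We do not prove an analogous statement for $\sT$, and we do not construct a conformal net with representation category $\cB$. What our first theorem shows is that the requirement on the center, from which the proposal of \cite{H1} starts, can be met for every unitary Reshetikhin--Turaev theory. Since degenerate braided categories also occur as centers, we expect that a dualizability theorem will have to use modularity in an essential way.

\subsection*{Outline}
Section~\ref{sec:prelim} fixes our conventions about bimodules and commutants. In section~\ref{sec:cuts}, we compute the commutant of the category associated to a cut. In section~\ref{sec:chains}, we construct factors and cuts from a braided category, and we recover the category from two overlapping cuts. The two theorems are proven in sections~\ref{sec:bicommutant} and~\ref{sec:chi}.

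\section{Preliminaries}\label{sec:prelim}

\subsection*{Bimodules}
All Hilbert spaces are separable. Let $M$ be a $\mathit{II}_1$ factor with trace $\tau$, and let $H\in\Bim(M)$. We call $\xi\in H$ \emph{bounded} if the maps $L_\xi:m\mapsto\xi m$ and $L^\op_\xi:m\mapsto m\xi$ extend to bounded operators $L^2M\to H$. For bounded vectors, we put $\langle\xi'|\xi\rangle:=L_{\xi'}^*L_\xi\in M$. The Connes fusion $H\boxtimes K$ is densely spanned by vectors $\xi\otimes\eta$ with $\xi$ bounded and $\eta\in K$, and
\[
\langle\xi\otimes\eta,\xi'\otimes\eta'\rangle=\big\langle\langle\xi'|\xi\rangle\eta,\eta'\big\rangle.
\]
The vector $\xi\otimes\eta$ is also defined when $\eta$ is bounded and $\xi$ is arbitrary. Fusion over a subfactor $Q$ is written $\boxtimes_Q$.

A bimodule $H$ is dualizable if and only if it is finitely generated on both sides. Its dual is then the conjugate $\bar H$, and Frobenius reciprocity holds: $\hom(K_1,\bar H\boxtimes K_2)\cong\hom(H\boxtimes K_1,K_2)$. A \emph{basis} of $H$ is a finite family of bounded vectors $b_k$ with $\sum L_{b_k}L_{b_k}^*=1$. We refer to \cite{AP,BDH} for these facts.

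Given a von Neumann subalgebra $N\subset M$, let
\[
H^N:=\{\xi\in H\,|\,n\xi=\xi n\ \ \forall n\in N\}
\]
be the space of $N$-central vectors. We have $(L^2M)^N=L^2(N'\cap M)$. Bounded vectors are dense in $H^N$. Indeed, for $\xi\in H^N$ the densities of $m\mapsto\langle m\xi,\xi\rangle$ and $m\mapsto\langle\xi m,\xi\rangle$ are affiliated with $N'\cap M$, and one can cut $\xi$ down by their spectral projections. The element of least norm in the closed convex hull of $\{u\xi u^*\,|\,u\in U(N)\}$ is $N$-central, and so
\begin{equation}\label{eq:dist}
\mathrm{dist}(\xi,H^N)\le\sup_{u\in U(N)}\|u\xi-\xi u\|.
\end{equation}

\begin{definition}
We write $\Bim(M|N)$ for the full subcategory of those $H\in\Bim(M)$ that are generated, as $M$-$M$-bimodules, by $H^N$.
\end{definition}

This category is closed under sub-bimodules, conjugates, and countable direct sums. It gets larger as $N$ gets smaller.

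\subsection*{Commutants}
Let $\sT\subset\Bim(M)$ be a full subcategory that contains $L^2M$ and is closed under fusion and conjugation. A \emph{half-braiding} of $K\in\Bim(M)$ with $\sT$ is a family of unitary bimodule maps $u_H:K\boxtimes H\to H\boxtimes K$, natural in $H\in\sT$, such that
\[
u_{H\boxtimes H'}=(1\otimes u_{H'})(u_H\otimes1).
\]
The \emph{commutant} $\sT'$ is the tensor category of pairs $(K,u)$; its morphisms are the bimodule maps compatible with the half-braidings. The \emph{center} $Z(\sT)$ is the subcategory of pairs with $K\in\sT$, and is braided by the maps $u_H$. The commutant of $\sT'$ is formed in the same way, using the forgetful functor $\sT'\to\Bim(M)$. The inverses of the maps $u_H$ define a functor $\sT\to\sT''$.

\begin{definition}[\cite{H1,HP1}]
If $M$ is hyperfinite and the functor $\sT\to\sT''$ is an equivalence, then $\sT$ is called a \emph{bicommutant category}.
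\end{definition}

\subsection*{Braided categories}
A unitary braided tensor category is a rigid $C^*$-tensor category with simple unit, subobjects, and finite direct sums, equipped with a unitary braiding $\beta$. We fix such a category $\cB$, which we may take to be strict, and we assume that its set $\Irr$ of simple objects is countable. We write $d_x$ for the dimension of an object and $\tr$ for the normalized spherical trace on $\End(x)$. In string diagrams, $\beta_{x,y}$ is the crossing in which $x$ passes over $y$.

\section{Cuts and their commutants}\label{sec:cuts}

\begin{definition}
A \emph{cut} of $M$ is a pair $(P,Q)$ of commuting subfactors for which there is a decomposition
\begin{equation}\label{eq:cut}
L^2M\cong\bigoplus_iP_i\otimes Q_i,
\end{equation}
compatible with the left and right actions of $P$ and $Q$. Here the $P_i$ are required to be pairwise non-isomorphic irreducible dualizable $P$-$P$-bimodules, and likewise for the $Q_i$.
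\end{definition}

The definition is symmetric in $P$ and $Q$. The vector $1\in L^2M$ generates a summand $L^2P\otimes L^2Q$, and no other summand contains non-zero $P$-central or $Q$-central vectors. Hence $P'\cap M=Q$ and $Q'\cap M=P$. We fix a cut for the rest of this section.

\begin{lemma}\label{lem:support}
For $H\in\Bim(M)$, let $H_0$ be the closed span of the $Q$-$Q$-sub-bimodules of $H$ that are isomorphic to some $Q_i$. Then
\[
\overline{H^QM}=H_0=\overline{MH^Q}.
\]
In particular, $H\in\Bim(M|Q)$ if and only if ${}_QH_Q$ embeds in a multiple of ${}_QL^2M_Q$. The category $\Bim(M|Q)$ is closed under fusion.
\end{lemma}

\begin{proof}
If $\xi\in H^Q$ is bounded, then $L_\xi$ is $Q$-bilinear. So $\overline{H^QM}\subset H_0$.

For the converse, let $w:Q_i\to H$ be $Q$-bilinear. Let $p_1,\dots,p_r$ be a basis of $P_i$ as a left module, so that $p_jx=\sum_l\rho(x)_{jl}p_l$ for some $*$-homomorphism $\rho:P\to M_r(P)$. For bounded $b\in Q_i$, put $\psi_j(b):=p_j\otimes b\in L^2M$. The element $\sum_j\psi_j(b)^*\psi_j(b')\in L^1M$ commutes with $P$, by the formula for $p_jx$, and so it lies in $L^1Q$. Pairing it with elements of $Q$, we find
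\begin{equation}\label{eq:psi}
\sum_j\psi_j(b)^*\psi_j(b')=c\,\langle b|b'\rangle,\qquad c:=\sum_j\|p_j\|^2,
\end{equation}
where the inner product on the right is $Q$-valued. In particular $\psi_j(b)\in M$. Now let $\{b_k\}$ be a basis of $Q_i$ as a right module, and put
\[
\zeta_j:=\sum_kw(b_k)\,\psi_j(b_k)^*.
\]
Since $w$ and $\psi_j$ are both $Q$-bilinear, $\zeta_j$ is $Q$-central. By \eqref{eq:psi}, we have $\sum_j\zeta_j\psi_j(b)=c\,w(b)$. So the range of $w$ lies in $\overline{H^QM}$.

The family $\{Q_i\}$ is closed under conjugation because $L^2M$ is self-conjugate. Applying the above to $\bar H$ therefore gives $\overline{MH^Q}=H_0$. It follows that $H_0$ is the sub-bimodule generated by $H^Q$. Finally, if $H,H'\in\Bim(M|Q)$, then the $Q$-central vectors $\xi\otimes\xi'$ generate $H\boxtimes H'$, because $H=\overline{MH^Q}$ and $H'=\overline{H'^QM}$.
\end{proof}

The next lemma is a version of the construction of the braiding in \cite{CJP}.

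\begin{lemma}\label{lem:flip}
For $K\in\Bim(M|P)$ and $H\in\Bim(M|Q)$, there is a unique unitary bimodule map
\[
e_{K,H}:K\boxtimes H\to H\boxtimes K
\]
that sends $\eta\otimes\xi$ to $\xi\otimes\eta$ for all bounded $\eta\in K^P$ and $\xi\in H^Q$. It is natural and multiplicative in each variable.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:support}, the vectors $m(\eta\otimes\xi)m'$ are total in the source, and the vectors $m(\xi\otimes\eta)m'$ are total in the target. Given a second pair $\eta',\xi'$, consider the maps
\[
\Psi(m):=\langle\eta'|m\eta\rangle,\qquad\Phi(m):=\langle\xi'|m\xi\rangle.
\]
They extend to the bounded operators $L_{\eta'}^*L^\op_\eta$ and $L_{\xi'}^*L^\op_\xi$ on $L^2M$. The first is $P$-bilinear, so by \eqref{eq:cut} it is of the form $\bigoplus1\otimes s_i$. The second is $Q$-bilinear, and so is of the form $\bigoplus t_i\otimes1$. They therefore commute, and
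\[
\langle m(\eta\otimes\xi)m',\eta'\otimes\xi'\rangle=\tau\big(\Phi\Psi(m)m'\big)=\tau\big(\Psi\Phi(m)m'\big)=\langle m(\xi\otimes\eta)m',\xi'\otimes\eta'\rangle.
\]
This gives the unitary $e_{K,H}$. Naturality and multiplicativity can be checked on tensor products of central vectors, where they are immediate.
\end{proof}

We now show that there are no other half-braidings. The bimodule $\Omega$ used below is an absorbing object in the sense of Henriques and Penneys, and the idea of testing half-braidings on such an object is taken from \cite{HP1,H2}.

\begin{theorem}\label{thm:cut}
A bimodule $K\in\Bim(M)$ admits a half-braiding with $\Bim(M|Q)$ if and only if $K\in\Bim(M|P)$. In that case, $e_{K,-}$ is the only such half-braiding.
\end{theorem}

\begin{proof}
Let $\Omega:=L^2M\boxtimes_QL^2M$. It is generated by the bounded $Q$-central vector $\omega:=1\otimes1$, and so lies in $\Bim(M|Q)$. For $p\in P$, we have bimodule endomorphisms
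\[
\rho(p):m\otimes m'\mapsto mp\otimes m',\qquad\lambda(p):m\otimes m'\mapsto m\otimes pm'
\]
of $\Omega$. Let $u$ be a half-braiding of $K$ with $\Bim(M|Q)$. By naturality, the unitary
\[
u_\Omega:K\boxtimes_QL^2M=K\boxtimes\Omega\longrightarrow\Omega\boxtimes K=L^2M\boxtimes_QK
\]
intertwines $\rho$ and $\lambda$, as well as the two outer actions of $M$.

View both sides as $P$-$P$-bimodules, using the outer left action and $\rho$. The source contains ${}_PK_P=K\boxtimes_QL^2Q$. The target is $\bigoplus_iP_i\otimes(Q_i\boxtimes_QK)$, a direct sum of copies of the $P_i$. So $K\in\Bim(M|P)$ by Lemma~\ref{lem:support}.

Next, consider on both sides the vectors $v$ that satisfy $pv=\rho(p)v$ and $\lambda(p)v=vp$ for all $p\in P$. In the source, by \eqref{eq:cut}, the second condition singles out $K\boxtimes_QL^2Q=K\otimes\omega$, and the first one then singles out $K^P\otimes\omega$. In the target we similarly get $\omega\otimes K^P$. Hence there is a unitary $w$ on $K^P$ such that
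\[
u_\Omega(\eta\otimes\omega)=\omega\otimes w\eta.
\]
For any $H\in\Bim(M|Q)$ and bounded $\xi\in H^Q$, the map $L^\op_\xi$ is $M$-$Q$-bilinear. It induces a bimodule map
\[
\delta_\xi:\Omega\to H\boxtimes_QL^2M=H\boxtimes\Omega,\qquad\omega\mapsto\xi\otimes\omega.
\]
Naturality with respect to $\delta_\omega$ shows that $u_{\Omega\boxtimes\Omega}$ sends $\eta\otimes\omega\otimes\omega$ to $\omega\otimes\omega\otimes w\eta$. Multiplicativity shows that it sends the same vector to $\omega\otimes\omega\otimes w^2\eta$. So $w=1$, which means that $u_\Omega=e_{K,\Omega}$.

The ranges of the maps $\delta_\xi$ span $H\boxtimes\Omega$, because $H=\overline{MH^Q}$. By naturality, $u$ and $e$ thus agree on $H\boxtimes\Omega$. By multiplicativity, $u_H\otimes1_\Omega=e_{K,H}\otimes1_\Omega$. Fusion with a non-zero bimodule over a factor is faithful, and so $u_H=e_{K,H}$.

Conversely, Lemma~\ref{lem:flip} provides a half-braiding for every $K\in\Bim(M|P)$.
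\end{proof}

\section{The factors associated to a braided category}\label{sec:chains}

\subsection*{Chains}
A \emph{chain} is a countable totally ordered set $S$ whose elements are labeled by objects $a_s\in\Irr$. We put $X_s:=1\oplus a_s$. A subset of $S$ is \emph{full} if every label occurs in it infinitely often. For a finite set $F\subset S$, let $X_F$ be the ordered tensor product of the $X_s$ with $s\in F$. For $x\in\cB$, put
\[
A_F(x):=\End(X_F\otimes x).
\]
Given $F\subset F'$, let $\sigma:X_{F'}\to X_{F'\setminus F}\otimes X_F$ be the shuffle braid in which the strands of $F$ pass over the other ones. We embed $A_F(x)$ in $A_{F'}(x)$ by
\[
m\mapsto(\sigma\otimes1_x)^*(1\otimes m)(\sigma\otimes1_x).
\]
In a string diagram, $m$ is drawn in an upper layer and the new strands pass beneath it. Embeddings of this kind appear in \cite{EW,JNP}. By naturality of the braiding, any braid that makes the strands of $F$ adjacent, and in which they only pass over the other strands, may be used in place of $\sigma$ to describe the subalgebra $A_F(1)$. The same holds for $A_F(x)$, with $x$ counted among the strands of $F$.

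These embeddings are transitive and preserve $\tr$. For $\Lambda\subset S$, let $A_\Lambda(x)$ be the tracial von Neumann completion of $\bigcup_{F\subset\Lambda}A_F(x)$, and let $E_\Lambda:A_S(x)\to A_\Lambda(x)$ be the trace-preserving conditional expectation. We write $A_\Lambda:=A_\Lambda(1)$, and embed this algebra in $A_\Lambda(x)$ by $m\mapsto m\otimes1_x$. Note that $A_\emptyset(x)=\End(x)$.

\begin{lemma}\label{lem:square}
For $F\subset S$ finite and $\Lambda\subset S$ arbitrary, we have $E_\Lambda(A_F(x))\subset A_{F\cap\Lambda}(x)$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is finite, and remove the strands of $F\setminus\Lambda$ one at a time. It is then enough to show that $E_{F'\setminus s}(A_F(x))\subset A_{F\setminus s}(x)$ whenever $s\in F\subset F'$. Let $W_1$ and $W_2$ be the tensor products of the strands of $F'\setminus F$ that lie to the left and to the right of $s$. Move the strands of $F\setminus s$, and $x$, over the other ones until they sit just to the right of $s$. An element of $A_F(x)$ becomes $1_{W_1}\otimes m\otimes1_{W_2}$. To compute $E_{F'\setminus s}$, one pulls $X_s$ to the left beneath $W_1$ and takes the normalized left partial trace. By naturality of the braiding, the closed strand slides out from under $W_1$. The result is $1_{W_1}\otimes m_0\otimes1_{W_2}$, where $m_0$ is the partial trace of $m$. This lies in $A_{F\setminus s}(x)$.
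\end{proof}

Let $G$ be a countable group that acts on $S$, preserving the order and the labels. We assume that every non-trivial conjugacy class of $G$ is infinite; the trivial group is allowed. The group acts on $A_S(x)$, and we put
\[
M(x):=A_S(x)\rtimes G,\qquad M:=M(1).
\]
Let $M(x,y)$ be the off-diagonal corner of $M(x\oplus y)$ consisting of the morphisms from $x$ to $y$. The following argument is of de Finetti type; compare \cite{GK}.

\begin{lemma}\label{lem:factor}
If $S$ is full and $x\neq0$, then $M'\cap M(x)=\End(x)$, and $M(x)$ is a $\mathit{II}_1$ factor.
\end{lemma}

\begin{proof}
Let $z=\sum z_gu_g\in M'\cap M(x)$. The function $g\mapsto\|z_g\|_2$ is constant on conjugacy classes, so $z\in A_S(x)$. Given $\varepsilon>0$, choose a finite set $F$ with $\|z-E_F(z)\|_2<\varepsilon$. Choose $F'$ disjoint from $F$ and with the same labels, counted with multiplicity. The braiding provides a unitary $v:X_{F'}\to X_F$. Let $\sigma:X_{F\cup F'}\to X_{F'}\otimes X_F$ and $\sigma':X_{F\cup F'}\to X_F\otimes X_{F'}$ be the shuffles that define the embeddings of $A_F(x)$ and $A_{F'}(x)$. The unitary $u:=\sigma'^*(v\otimes v^*)\sigma\in M$ conjugates $A_F(x)$ onto $A_{F'}(x)$, and it commutes with $z$. Hence $z$ is within $\varepsilon$ of some $z'\in A_{F'}(x)$. By Lemma~\ref{lem:square}, we have $E_F(z')\in\End(x)$, and $\|z-E_F(z')\|_2<2\varepsilon$. So $z\in\End(x)$.

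In particular, a central element of $M(x)$ lies in the center of $\End(x)$. For any simple summands $a,b$ of $x$, there is a site $s$ with $\hom(X_s\otimes a,X_s\otimes b)\ne0$. So the element takes the same value on $a$ and on $b$, and is a scalar. Finally, $M(x)$ is infinite-dimensional because the label $1$ occurs infinitely often.
\end{proof}

From now on $S$ is full. Let $H_x$ be the completion of $M(1,x)$ for the norm $\tau(\xi^*\xi)^{1/2}$. It is an $M$-$M$-bimodule, with $m\xi m':=(m\otimes1_x)\xi m'$. The elements of $M(1,x)$ are bounded vectors, with $\langle\xi'|\xi\rangle=\xi'^*\xi$ and $\|L^\op_\xi\|\le d_x^{1/2}\|L_\xi\|$.

\begin{proposition}\label{prop:functor}
The assignment $x\mapsto H_x$ is a fully faithful unitary tensor functor $\cB\to\Bim(M)$. Each $H_x$ is dualizable, and has a basis consisting of $\lceil d_x\rceil$ partial isometries in $M(1,x)$.
\end{proposition}

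\begin{proof}
In the factor $M(1\oplus x)$, the trace of the projection onto $x$ is $d_x$ times that of the projection onto $1$. This gives partial isometries $\xi_j\in M(1,x)$ with $\sum\xi_j\xi_j^*=1$. The right $M$-linear maps $H_x\to H_y$ are the left multiplications by elements of $M(x,y)$. By Lemma~\ref{lem:factor}, the bimodule maps are those in $\hom(x,y)$. The maps
\[
H_x\boxtimes H_y\to H_{x\otimes y},\qquad\xi\otimes\eta\mapsto(\xi\otimes1_y)\eta
\]
are isometric, natural, and associative. They are onto, since any $\zeta\in M(1,x\otimes y)$ is the image of $\sum\xi_j\otimes(\xi_j^*\otimes1_y)\zeta$. Tensor functors preserve duals.
\end{proof}

\subsection*{Cutting a chain}
Suppose that $S=S_1\sqcup S_2$, where both parts are full and $S_1$ lies to the left of $S_2$. Suppose also that $G=G_1\times G_2$, where $G_i$ preserves $S_i$ and fixes the other part pointwise. Put
\[
Q:=A_{S_1}\rtimes G_1,\qquad P:=A_{S_2}\rtimes G_2.
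\]
The above constructions apply to each of the two parts, and yield subspaces $Q(1,x)$ and $P(1,x)$ of $M(1,x)$. Let $Q_x$ be the closure of $Q(1,x)$ in $H_x$. Thus $x\mapsto Q_x$ is the functor of Proposition~\ref{prop:functor} for the factor $Q$.

\begin{proposition}\label{prop:chaincut}
In the above situation:
\begin{enumerate}
\item[(i)] The pair $(P,Q)$ is a cut of $M$. The $Q$-$Q$-bimodules occurring in \eqref{eq:cut} are the $Q_a$ for $a\in\Irr$.
\item[(ii)] We have $Q(1,x)\subset H_x^P$ and $P(1,x)\subset H_x^Q$, and each of these two spaces contains a basis of $H_x$ consisting of $\lceil d_x\rceil$ partial isometries. In particular, $H_x$ lies in both $\Bim(M|P)$ and $\Bim(M|Q)$.
\item[(iii)] The map $e_{H_x,H_y}$ corresponds to $\beta_{x,y}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y=X_{F_1}$ and $Z=X_{F_2}$, for finite sets $F_i\subset S_i$.

(i) By Frobenius reciprocity and semisimplicity, the map
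\[
\bigoplus_{a\in\Irr}\hom(Y,Y\otimes a)\otimes\hom(a\otimes Z,Z)\to\End(Y\otimes Z),\quad q\otimes p\mapsto(1_Y\otimes p)(q\otimes1_Z)
\]
is bijective. Taking the partial trace over $Z$ shows that the summands are orthogonal, and that the inner product on the summand $a$ is $d_a^{-1}\tr(q'^*q)\,\tr(pp'^*)$. These decompositions are compatible with enlarging $F_1$ and $F_2$, with the actions of $\End(Y)$ and $\End(Z)$, and with the action of $G$. Completing them and tensoring with $\ell^2G_1\otimes\ell^2G_2$, we get $L^2M\cong\bigoplus_aQ_a\otimes P_a$. Here $P_a$ is the conjugate of the bimodule obtained from $S_2$ by attaching the strand $a$ on the left instead of on the right. By Proposition~\ref{prop:functor} and its mirror image, the $Q_a$ are irreducible, dualizable, and pairwise non-isomorphic, and so are the $P_a$.

(ii) Morphisms $\eta_0:Y\to Y\otimes x$ and $\xi_0:Z\to Z\otimes y$ correspond to the elements
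\[
\eta=(1_Y\otimes\beta_{x,Z})(\eta_0\otimes1_Z)\in Q(1,x),\qquad\xi=1_Y\otimes\xi_0\in P(1,y).
\]
The first commutes with $\End(Z)$ by naturality, and is fixed by $G_2$. The second commutes with $\End(Y)$ and is fixed by $G_1$. The elements of $G_1$ commute with $P$, and those of $G_2$ commute with $Q$. This proves the two inclusions. The bases are provided by Proposition~\ref{prop:functor}, applied to $Q$ and to $P$.

(iii) For $\eta$ and $\xi$ as above, we have
\[
(\xi\otimes1_x)\eta=(1_Y\otimes\beta_{x,Z\otimes y})(\eta_0\otimes\xi_0)=(1_{Y\otimes Z}\otimes\beta_{x,y})(\eta\otimes1_y)\xi.
\]
So $\beta_{x,y}$ sends $\eta\otimes\xi$ to $\xi\otimes\eta$, and these vectors generate $H_x\boxtimes H_y$.
\end{proof}

\subsection*{Cutting along a subset}
Now let $G$ be trivial and let $S=\IN$, ordered so that $n+1$ lies to the left of $n$. Writing $[n]:=\{1,\dots,n\}$, the inclusion $A_{[n]}\subset A_{[n+1]}$ is $m\mapsto1\otimes m$, and involves no crossings. For $\Lambda\subset\IN$, we can therefore define two subalgebras of $M=A_\IN$. The first is $Q_\Lambda:=A_\Lambda$, in which morphisms on the strands of $\Lambda$ pass over all other strands. The second, $P_\Lambda$, is defined in the same way except that they pass \emph{under} all other strands.

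Both algebras increase with $\Lambda$, and both are generated by the algebras of the finite subsets of $\Lambda$. We have $P_{[n]}=Q_{[n]}$ and $P_{\{s\}}=Q_{\{s\}}$. If $\Lambda$ and $\Lambda'$ are disjoint, then $P_\Lambda$ commutes with $Q_{\Lambda'}$, as the two are drawn in different layers.

\begin{lemma}\label{lem:comb}
If $\Lambda\subset\IN$ and its complement $\Lambda^c$ are both full, then the conclusions of Proposition~\ref{prop:chaincut} hold for $P=P_\Lambda$ and $Q=Q_{\Lambda^c}$.
\end{lemma}

\begin{proof}
Let $S'=S_1\sqcup S_2$, where $S_1$ is $\Lambda^c$ with its given order and $S_2$ is $\Lambda$ with the reverse order. Let $X'_{[n]}$ be the tensor product of $X_1,\dots,X_n$ in the order of $S'$. Define braids $w_n:X_{[n]}\to X'_{[n]}$ recursively by
\[
w_n:=\begin{cases}1_{X_n}\otimes w_{n-1}&\text{if }n\notin\Lambda,\\ \beta_{X'_{[n-1]},X_n}^{-1}(1_{X_n}\otimes w_{n-1})&\text{if }n\in\Lambda.\end{cases}
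\]
That is, each new strand of $\Lambda$ is pulled to the far right beneath all earlier strands. By construction, conjugation by $w_n\otimes1_x$ intertwines the embeddings for $\IN$ with those for $S'$. It therefore defines isomorphisms $A_\IN(x)\cong A_{S'}(x)$, compatible with the tensor functors of Proposition~\ref{prop:functor}. In $w_n$, the strands of $\Lambda^c$ keep their order and only pass over those of $\Lambda$. So these isomorphisms send $A_{\Lambda^c}(x)$ to $A_{S_1}(x)$, and $P_\Lambda$ to $A_{S_2}$.
\end{proof}

\subsection*{Overlapping cuts}
The category $\cB$ is recovered from two cuts that differ by an infinite amount.

\begin{proposition}\label{prop:overlap}
Let $(P,Q)$ and $(\tilde P,\tilde Q)$ be cuts of $M$ as in Proposition~\ref{prop:chaincut} or Lemma~\ref{lem:comb}, with $\tilde Q\subset Q$. Suppose that $Q$ has a cut $(D,\tilde Q)$, and that every $\tilde Q_a$ occurs in $L^2Q$. Then the objects of
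\[
\Bim(M|Q)\cap\Bim(M|\tilde P)
\]
are exactly the countable direct sums of the $H_a$, $a\in\Irr$.
\end{proposition}

\begin{proof}
The $H_a$ lie in the intersection by Proposition~\ref{prop:chaincut}(ii). Note that $P$ and $D$ both commute with $\tilde Q$, and so are contained in $\tilde P$.

We first show that $\tilde P\vee Q=M$. The space $L^2(\tilde P\vee Q)$ is invariant under the left and right actions of $\tilde P$ and $\tilde Q$. It is therefore a sum of some of the pairwise non-isomorphic irreducible summands $\tilde P_a\otimes\tilde Q_a$ of $L^2M$. It contains a copy of every $\tilde Q_a$, so no summand is missing.

Next, let $L\in\Bim(M|\tilde P)$. We claim that a vector of $L$ that is central for $P$ and for $Q$ is central for $M$. We have
\[
(P\vee D)'\cap M=D'\cap Q=\tilde Q=\tilde P'\cap M.
\]
So in $L^2M$, every $(P\vee D)$-central vector is $\tilde P$-central. By Lemma~\ref{lem:support}, the same holds in $L$. As $D\subset Q$ and $\tilde P\vee Q=M$, the claim follows.

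Now let $K\neq0$ lie in the intersection. The space $K^P$ contains $K^{\tilde P}$, and so is a non-zero $Q$-$Q$-sub-bimodule of $K$. By Lemma~\ref{lem:support}, it contains a copy of some $Q_a$. The $M$-valued and $Q$-valued inner products agree on $Q(1,\bar a)\subset H_{\bar a}^P$, so we get $Q$-bilinear isometries
\[
L^2Q\to Q_{\bar a}\boxtimes_QQ_a\to Q_{\bar a}\boxtimes_QK^P\to(H_{\bar a}\boxtimes K)^P.
\]
The image of $1\in L^2Q$ is central for $P$ and $Q$. Since $H_{\bar a}\boxtimes K\in\Bim(M|\tilde P)$, it is central for $M$. Hence $H_{\bar a}\boxtimes K$ contains $L^2M$, and $K$ contains $H_a$ by Frobenius reciprocity. The intersection is closed under sub-bimodules, so a maximal orthogonal family of copies of the various $H_a$ exhausts $K$.
\end{proof}

\section{The bicommutant category}\label{sec:bicommutant}

Partition $\IN$ into infinite sets $C_1,C_2,\dots$, which we call \emph{columns}, and choose the labels so that every column is full. The algebra $M=A_\IN$ is the hyperfinite $\mathit{II}_1$ factor. Put
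\[
\Lambda_n:=C_1\cup\dots\cup C_n,\qquad P^n:=P_{\Lambda_n},\qquad Q^n:=Q_{\Lambda_n^c}.
\]
By Lemma~\ref{lem:comb}, the pairs $(P^n,Q^n)$ are cuts. The $P^n$ increase and the $Q^n$ decrease.

\begin{definition}
Let $\sT\subset\Bim(M)$ be the full subcategory of those $H$ that are generated by $\bigcup_nH^{Q^n}$. Let $\sU:=\bigcap_n\Bim(M|P^n)$.
\end{definition}

Every $H\in\sT$ is the closure of the increasing union of its sub-bimodules $\overline{H^{Q^n}M}\in\Bim(M|Q^n)$. Both $\sT$ and $\sU$ are therefore closed under fusion, conjugates, sub-bimodules, and countable direct sums.

\begin{lemma}\label{lem:Tprime}
A bimodule admits a half-braiding with $\sT$ if and only if it lies in $\sU$, and the half-braiding is then unique. The forgetful functor identifies $\sT'$ with $\sU$.
\end{lemma}

\begin{proof}
A half-braiding of $K$ with $\sT$ restricts to one with each $\Bim(M|Q^n)$. By Theorem~\ref{thm:cut}, we then have $K\in\sU$, and all the restrictions are determined. By naturality, they determine the half-braiding. Conversely, let $K\in\sU$. Lemma~\ref{lem:flip} gives a half-braiding with each $\Bim(M|Q^n)$. By uniqueness, these are compatible as $n$ increases, and so they extend by continuity to a half-braiding with $\sT$. They are natural in $K$, so every bimodule map between objects of $\sU$ is a morphism in $\sT'$.
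\end{proof}

To compute the commutant of $\sU$, we use a second family of cuts. Call $\Theta\subset\IN$ \emph{thin} if it is full and meets every column in a finite set. Any set that meets every column in a finite set is contained in a thin one: add, from each $C_k$, one site for each of the first $k$ labels. The complement of a thin set is full, so $(P_{\Theta^c},Q_\Theta)$ is a cut.

\begin{lemma}\label{lem:thin}
If $\Theta$ is thin, then $\Bim(M|P_{\Theta^c})\subset\sU$. Every object of $\sU$ is the closed span of sub-bimodules that belong to categories of this form.
\end{lemma}

\begin{proof}
All the categories involved are closed under sub-bimodules. For each of the two statements, it is therefore enough to find one non-zero central vector in an arbitrary non-zero object.

Let $0\neq K\in\Bim(M|P_{\Theta^c})$ and fix $n$. The set $F:=\Theta\cap\Lambda_n$ is finite. Put $N:=P_{\Lambda_n\setminus F}\subset P_{\Theta^c}$, and let $p$ be the product, over $s\in F$, of the projections of $X_s=1\oplus a_s$ onto the first summand. Then $p\in P^n$ and $pP^np=pN$. The projection $p$ also lies in $N'\cap M=Q_{\Lambda_n^c\cup F}$, which is a factor. Since $K^N$ is a non-zero bimodule over that factor, it contains a non-zero vector $\eta=p\eta p$. This vector is central for $pP^np$. Choose finitely many partial isometries $v_j$ in the factor $P^n$ with $v_1=p$, $v_j^*v_j\le p$, and $\sum v_jv_j^*=1$. Then $\eta':=\sum v_j\eta v_j^*$ is $P^n$-central, and $p\eta'p=\eta\ne0$. This proves the first statement.

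Now let $0\ne K\in\sU$. We construct sets $W_1\subset W_2\subset\cdots$, with $W_n$ cofinite in $\Lambda_n$, and $P_{W_n}$-central vectors $\eta_n\in K$ with $\|\eta_{n+1}-\eta_n\|\le2^{-n-1}$. Start with $W_1=C_1$ and any unit vector $\eta_1\in K^{P^1}$. Given $W_n$, put
\[
V_h:=W_n\cup(C_{n+1}\setminus[h]).
\]
We claim that $\bigcup_hK^{P_{V_h}}$ is dense in $K^{P_{W_n}}$. All the algebras in question lie in $P^{n+1}$. As a $P^{n+1}$-$P^{n+1}$-bimodule, $K$ is a summand of a multiple of $L^2M$ by Lemma~\ref{lem:support}. So it is enough to prove the claim for $L^2M$. There, the $P_{W_n}$-central vectors form $L^2(Q_{W_n^c})$, by Lemma~\ref{lem:comb}. That space is densely spanned by the $Q_F$ for finite $F\subset W_n^c$, and $Q_F$ commutes with $P_{V_h}$ as soon as $F\subset[h]$. This proves the claim. We can thus take $W_{n+1}=V_h$ for large $h$, and find $\eta_{n+1}$.

The limit $\eta:=\lim\eta_n$ is non-zero. It is central for every $P_{W_n}$, and hence for $P_W$, where $W:=\bigcup W_n$. The complement of $W$ meets every column in a finite set, so it is contained in a thin set $\Theta$. The vector $\eta$ is then $P_{\Theta^c}$-central.
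\end{proof}

\begin{lemma}\label{lem:diagonal}
If $H\in\Bim(M|Q_\Theta)$ for every thin set $\Theta$, then $H\in\sT$.
\end{lemma}

\begin{proof}
Let $\xi\in H$. By \eqref{eq:dist}, it is enough to show that the decreasing sequence
\[
\sup_{u\in U(Q^n)}\|u\xi-\xi u\|
\]
tends to zero. Suppose not. By Kaplansky's density theorem, there are $\varepsilon>0$, finite sets $F_n\subset\Lambda_n^c$, and unitaries $u_n\in Q_{F_n}$ such that $\|u_n\xi-\xi u_n\|>\varepsilon$ for all $n$. The column $C_k$ meets $F_n$ only if $n<k$. So $\bigcup F_n$ is contained in a thin set $\Theta$.

By Lemma~\ref{lem:support}, the vector $\xi$ is within $\varepsilon/2$ of a finite sum $\xi'=\sum\xi_jm_j$, with $\xi_j\in H^{Q_\Theta}$ and $m_j\in P_{[h]}$ for some $h$. For large $n$, the set $F_n$ is disjoint from $[h]$. Then $u_n$ commutes with the $m_j$ as well as with the $\xi_j$, and so with $\xi'$. This gives $\|u_n\xi-\xi u_n\|\le\varepsilon$, a contradiction.
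\end{proof}

\begin{theorem}\label{thm:main}
The category $\sT$ is a bicommutant category, and $x\mapsto H_x$ extends to a unitary braided equivalence $\Hilb(\cB)\simeq Z(\sT)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:Tprime}, we have $\sT''=\sU'$. The functor $\sT\to\sU'$ does not change the underlying bimodules and maps, and $\sT$ is full in $\Bim(M)$. So it is fully faithful.

Let $(H,u)\in\sU'$. For every thin $\Theta$, Lemma~\ref{lem:thin} allows us to restrict $u$ to $\Bim(M|P_{\Theta^c})$. Apply Theorem~\ref{thm:cut}, with the two halves of the cut $(P_{\Theta^c},Q_\Theta)$ exchanged. It shows that $H\in\Bim(M|Q_\Theta)$, and that the restriction of $u$ is uniquely determined. By Lemma~\ref{lem:diagonal}, we get $H\in\sT$. By naturality and the second statement of Lemma~\ref{lem:thin}, $H$ has only one half-braiding with $\sU$. So $(H,u)$ is the image of $H\in\sT$, and $\sT\to\sT''$ is an equivalence.

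By Lemma~\ref{lem:Tprime}, the center $Z(\sT)$ is the full subcategory $\sT\cap\sU$ of $\Bim(M)$. It contains the $H_x$ by Proposition~\ref{prop:chaincut}(ii). Conversely, an object of $\sT\cap\sU$ is the closure of an increasing union of sub-bimodules
\[
K_n\in\Bim(M|Q^n)\cap\Bim(M|P^{n+1}).
\]
Apply Lemma~\ref{lem:comb} to the chain $\Lambda_n^c$ and its subset $C_{n+1}$. It gives a cut $(D,Q^{n+1})$ of $Q^n$ in which all the bimodules $(Q^{n+1})_a$ occur. By Proposition~\ref{prop:overlap}, each $K_n$ is then a direct sum of copies of the $H_a$. Together with Proposition~\ref{prop:functor}, this shows that $\Hilb(\cB)\to Z(\sT)$ is a unitary tensor equivalence. It preserves the braiding by Proposition~\ref{prop:chaincut}(iii).
\end{proof}

\begin{remark}
The last argument uses only that the sets $\Lambda_n$ and $\Lambda_{n+1}$ differ by a full set. The proof that $\sT=\sT''$ uses more, namely that the sets contained in finitely many columns are exactly those that meet every thin set in a finite set. The sequence $\Lambda_n$ thus has no limiting position at which the unwanted objects of the center could reappear.
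\end{remark}

\section{Connes' invariant}\label{sec:chi}

We recall the definitions from \cite{CJP}. A \emph{central sequence} in $M$ is a norm bounded sequence $(z_k)$ with $\|z_km-mz_k\|_2\to0$ for all $m\in M$. A dualizable bimodule $K$ is \emph{centrally trivial} if $\|z_k\xi-\xi z_k\|\to0$ for all central sequences and all $\xi\in K$. It is \emph{approximately inner} if there are bounded vectors $b_1^{(k)},\dots,b_r^{(k)}\in K$, with $\sup_{i,k}\|L_{b_i^{(k)}}\|<\infty$, such that
\begin{equation}\label{eq:approx}
\sum_ib_i^{(k)}\langle b_i^{(k)}|\xi\rangle\to\xi\qquad\text{and}\qquad\|mb_i^{(k)}-b_i^{(k)}m\|\to0
\end{equation}
for all bounded $\xi\in K$ and all $m\in M$. The category $\tilde\chi(M)$ consists of the dualizable bimodules that, together with their conjugates, have both properties. If $\{c_j\}$ is a basis of $H$, then the braiding $K\boxtimes H\to H\boxtimes K$ is the pointwise limit of the right $M$-linear maps
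\begin{equation}\label{eq:braid}
\sum_{i,j}L_{c_j\otimes b_i^{(k)}}L_{b_i^{(k)}\otimes c_j}^*.
\end{equation}
It does not depend on the choices.

We modify the construction of the previous section so that central sequences move out of every finite set of columns. The use of spectral gap for this purpose goes back to \cite{Connes}; see also \cite{Popa2,CJP}. Let $\Gamma$ be the free group on two generators $g_1,g_2$, equipped with a left-invariant total order. Order $\Irr$ in any way. Let $C$ be the chain $\Gamma\times\Irr$, ordered lexicographically and labeled by the second coordinate. It is full, and $\Gamma$ acts freely on it, preserving the order and the labels. Let
\[
S:=\cdots\sqcup C_3\sqcup C_2\sqcup C_1,\qquad G:=\bigoplus_{k\ge1}\Gamma,\qquad M:=A_S\rtimes G,
\]
where the $C_k$ are copies of $C$, placed in the order shown, and the $k$th copy of $\Gamma$ acts on $C_k$. With the evident notation, put
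\[
P^n:=A_{S_{\le n}}\rtimes G_{\le n},\qquad Q^n:=A_{S_{>n}}\rtimes G_{>n}.
\]
By Proposition~\ref{prop:chaincut}, these are cuts of $M$. The union of the $P^n$ is dense in $M$, so any bounded sequence $z_n\in Q^n$ is central. As the $Q^n$ are $\mathit{II}_1$ factors, $M$ has non-commuting central sequences; that is, $M$ is McDuff.

\begin{lemma}\label{lem:gap}
For every $n$, there are unitaries $u_1,u_2\in M$ and a constant $c$ such that
\[
\mathrm{dist}(z,L^2Q^n)\le c\,\max_j\|u_jz-zu_j\|_2\qquad\forall z\in L^2M.
\]
\end{lemma}

\begin{proof}
Embed $\Gamma$ diagonally in $G_{\le n}$, and let $u_j$ be the image of $g_j$. The conjugation action of $\Gamma$ on $L^2M$ fixes $L^2Q^n$. The orthogonal complement of that subspace is
\[
\big(V\otimes\ell^2G\big)\oplus\big(L^2A_{S_{>n}}\otimes\ell^2(G\setminus G_{>n})\big),\qquad V:=L^2A_S\ominus L^2A_{S_{>n}}.
\]
Since $\Gamma$ is not amenable, it is enough to show that this complement is weakly contained in the regular representation.

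The second summand is a sum of quasi-regular representations with cyclic stabilizers, and so has that property. By Lemma~\ref{lem:square}, the space $V$ is densely spanned by the spaces $V\cap A_F$ for finite $F$. Let $m\in V\cap A_F$. The action on $S_{\le n}$ is free, so we have $gF\cap F\subset S_{>n}$ for all but finitely many $g\in\Gamma$. For such $g$, Lemma~\ref{lem:square} gives $E_F(gm)=E_{gF\cap F}(gm)=0$, and hence $\langle gm,m\rangle=0$. So $V$ embeds in a multiple of the regular representation. By Fell's absorption principle, so does $V\otimes\ell^2G$.
\end{proof}

\begin{theorem}
The functor $x\mapsto H_x$ is a unitary braided equivalence $\cB\simeq\tilde\chi(M)$.
\end{theorem}

\begin{proof}
We first check that $H_x\in\tilde\chi(M)$. Since $\bar H_x\cong H_{\bar x}$, we need not consider conjugates separately. By Proposition~\ref{prop:chaincut}(ii), $H_x$ has for every $k$ a $P^k$-central basis $\{b_i^{(k)}\}$ consisting of $\lceil d_x\rceil$ partial isometries. These vectors are uniformly bounded on both sides, and $\bigcup P^k$ is dense in $M$. So they satisfy \eqref{eq:approx}. The bimodule $H_x$ also has a $Q^1$-central basis. By Lemma~\ref{lem:gap}, every central sequence is asymptotically contained in $Q^1$. It therefore asymptotically commutes with that basis, and so with every vector of $H_x$.

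Now evaluate \eqref{eq:braid} for $K=H_x$ and $H=H_y$, using the above vectors $b_i^{(k)}$ and a $Q^1$-central basis $\{c_j\}$ of $H_y$. The $c_j$ are also $Q^k$-central, and $\{b_i^{(k)}\otimes c_j\}$ is a basis of $H_x\boxtimes H_y$. So \eqref{eq:braid} is the map $e_{H_x,H_y}$ for the cut $(P^k,Q^k)$. By Proposition~\ref{prop:chaincut}(iii), it corresponds to $\beta_{x,y}$ for every $k$. Our functor is thus braided, and it is fully faithful by Proposition~\ref{prop:functor}.

It remains to show that it is essentially surjective. Let $K\in\tilde\chi(M)$ be irreducible, and let $0\neq\xi\in K$. Every sequence of unitaries $v_n\in Q^n$ is central, so $\sup_{v\in U(Q^n)}\|v\xi-\xi v\|\to0$. By \eqref{eq:dist}, we have $K\in\Bim(M|Q^n)$ for some $n$.

We claim that also $K\in\Bim(M|P^{n+1})$. Take $b_i^{(k)}$ as in \eqref{eq:approx}, and let $B$ be a bound for the norms $\|L_{b_i^{(k)}}\|$. Take $u_1$, $u_2$, and $c$ as in Lemma~\ref{lem:gap}, for $n+1$, and put
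\[
\varepsilon_k:=\max_{i,j}\|u_jb_i^{(k)}-b_i^{(k)}u_j\|.
\]
Fix $b=b_i^{(k)}$, and let $z_h^{(l)}:=\langle b_h^{(l)}|b\rangle$. Comparing $z_h^{(l)}=\langle u_jb_h^{(l)}|u_jb\rangle$ with $u_j^*z_h^{(l)}u_j=\langle b_h^{(l)}u_j|bu_j\rangle$, we see that these two elements differ by at most $B(\varepsilon_k+\varepsilon_l)$ in $\|\cdot\|_2$. By Lemma~\ref{lem:gap}, every unitary $v\in P^{n+1}$ therefore satisfies
\[
\|vz_h^{(l)}-z_h^{(l)}v\|_2\le2cB(\varepsilon_k+\varepsilon_l).
\]
The $z_h^{(l)}$ are bounded in norm, so \eqref{eq:approx} gives
\[
vb-bv=\lim_l\sum_hb_h^{(l)}\big(vz_h^{(l)}-z_h^{(l)}v\big).
\]
Hence $\|vb-bv\|\le2rcB^2\varepsilon_k$, uniformly in $v$. By \eqref{eq:dist}, the distance from $b_i^{(k)}$ to $K^{P^{n+1}}$ tends to zero as $k\to\infty$. By \eqref{eq:approx}, the vectors $b_i^{(k)}$ do not all tend to zero. So $K^{P^{n+1}}\neq0$, and the claim follows.

Finally, Proposition~\ref{prop:chaincut}, applied to the chain $S_{>n+1}\sqcup C_{n+1}$, gives a cut $(D,Q^{n+1})$ of $Q^n$ in which all the $(Q^{n+1})_a$ occur. By Proposition~\ref{prop:overlap}, we conclude that $K\cong H_a$ for some $a\in\Irr$.
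\end{proof}

\begin{corollary}
Let $L$ be a countable abelian group and let $q:L\to U(1)$ be a quadratic form. Then there is a McDuff factor $M$ with $(\chi(M),\kappa)\cong(L,q)$.
\end{corollary}

\begin{proof}
There is a unitary braided tensor category $\cB$ whose simple objects are invertible and form the group $L$, and for which $\beta_{a,a}=q(a)$ \cite{JS}. The bimodules $H_a$ have dimension one on both sides, and so come from automorphisms of $M$. For such bimodules, approximate innerness and central triviality have their usual meaning, and the self-braiding is Jones' invariant $\kappa$ \cite{CJP}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} C.~Anantharaman and S.~Popa. \emph{An introduction to $\mathit{II}_1$ factors}. Book draft.

\bibitem{BDH} A.~Bartels, C.~L. Douglas, and A.~Henriques. Dualizability and index of subfactors. \emph{Quantum Topol.}, 5:289--345, 2014.

\bibitem{BDH5} A.~Bartels, C.~L. Douglas, and A.~Henriques. Conformal nets V: dualizability. arXiv:1905.03393.

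\bibitem{Chen} Q.~Chen. Gauging the categorical Connes' $\tilde\chi(M)$. Preprint.

\bibitem{CJP} Q.~Chen, C.~Jones, and D.~Penneys. A categorical Connes' $\chi(M)$. arXiv:2111.06378.

\bibitem{Connes} A.~Connes. Sur la classification des facteurs de type II. \emph{C. R. Acad. Sci. Paris S\'er. A}, 281:13--15, 1975.

\bibitem{EW} J.~Erlijman and H.~Wenzl. Subfactors from braided $C^*$ tensor categories. \emph{Pacific J. Math.}, 231:361--399, 2007.

\bibitem{GK} R.~Gohm and C.~K\"ostler. Noncommutative independence from the braid group $\mathbb B_\infty$. \emph{Comm. Math. Phys.}, 289:435--482, 2009.

\bibitem{H1} A.~Henriques. What Chern--Simons theory assigns to a point. \emph{Proc. Natl. Acad. Sci. USA}, 114:13418--13423, 2017.

\bibitem{H2} A.~Henriques. Bicommutant categories from conformal nets. arXiv:1701.02052.

\bibitem{HP1} A.~Henriques and D.~Penneys. Bicommutant categories from fusion categories. \emph{Selecta Math.}, 23:1669--1708, 2017.

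\bibitem{HP2} A.~Henriques and D.~Penneys. Representations of fusion categories and their commutants. \emph{Selecta Math.}, 29, 2023.

\bibitem{JNP} C.~Jones, P.~Naaijkens, and D.~Penneys. Holography for bulk-boundary local topological order. Preprint, 2025.

\bibitem{Jones} V.~F.~R. Jones. Notes on Connes' invariant $\chi(M)$. Unpublished, 1980.

\bibitem{JS} A.~Joyal and R.~Street. Braided tensor categories. \emph{Adv. Math.}, 102:20--78, 1993.

\bibitem{LR} R.~Longo and K.-H. Rehren. Nets of subfactors. \emph{Rev. Math. Phys.}, 7:567--597, 1995.

\bibitem{Ocneanu} A.~Ocneanu. Quantized groups, string algebras and Galois theory for algebras. In \emph{Operator algebras and applications, Vol.~2}, pages 119--172. Cambridge Univ. Press, 1988.

\bibitem{Popa1} S.~Popa. Symmetric enveloping algebras, amenability and AFD properties for subfactors. \emph{Math. Res. Lett.}, 1:409--425, 1994.

\bibitem{Popa2} S.~Popa. On spectral gap rigidity and Connes invariant $\chi(M)$. \emph{Proc. Amer. Math. Soc.}, 138:3531--3539, 2010.

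\end{thebibliography}

\end{document}
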